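\documentclass[a4paper,10pt]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\Pr}{\mathbb P}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\e}{\mathrm e}
\newcommand{\ve}{\boldsymbol e}
\renewcommand{\d}{\mathrm d}
\newcommand{\eps}{\epsilon}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\one}{\mathbf 1}
\newcommand{\av}[1]{\langle #1\rangle}

\title{\large Ballisticity and the Einstein relation for Mott variable-range hopping in dimensions $d\ge2$}
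\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\vspace{-1.5cm}
\begin{abstract}
We consider Mott variable-range hopping on a marked Poisson point process in $\R^d$ ($d\ge 2$) under a constant external field.
For every density, temperature and admissible non-zero field, we show that the walk has a deterministic, strictly positive velocity.
The probability of a slowdown up to time $t$ is $\exp(-\Theta((\log t)^d))$.
We then prove the Einstein relation: the derivative of the velocity at zero field equals the diffusion coefficient of the unperturbed walk.
Hence the known Mott-law bounds for the diffusion coefficient hold for the mobility.
The proofs rest on a path argument for the principal Dirichlet eigenvalue, a loss of memory at long jumps, and an occupation estimate that is uniform in the field.
\end{abstract}

\tableofcontents

\section{Introduction}

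In dimensions two and higher, an electron that hops between randomly placed impurities moves at positive speed in any field, and its response to a weak field is given by its equilibrium diffusivity.
This paper proves both statements.
On the line, the corresponding questions were answered by Faggionato, Gantert and Salvi \cite{FGS1,FGS2}.
For $d\ge2$ they have, to our knowledge, remained open, and even the existence of the velocity was unknown.

The impurities form a Poisson point process $\xi\subset\R^d$, and each $x\in\xi$ carries a random energy $\eta_x$.
In a field of strength $b\in[0,1)$ along the first axis, the electron performs the Markov chain $X_t$ with generator
\begin{align}\label{equ:gen}
 (\mathcal L f)(x)=\sum_{y\in\xi}\e^{-|x-y|-U(\eta_x,\eta_y)+b(y^1-x^1)}\bigl(f(y)-f(x)\bigr)\qquad(x\in\xi)\,.
\end{align}
Here $U$ is bounded and symmetric, and $x^1$ is the first coordinate of $x$.
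Let $\ve$ be the first unit vector and let $D$ be the diffusion coefficient at $b=0$. We show that
\begin{align*}
 d\ge2\ \Rightarrow\ \begin{cases}
 X_t/t\to v(b)\ve\ \text{ a.s., with $v(b)>0$ for all $b\in(0,1)$, and}\\
 v(b)/b\to D\ \text{ as } b\downarrow0\,.
 \end{cases}
\end{align*}

The second line is the Einstein relation, and it has a particular role in this model.
Mott's law predicts the low-temperature decay of the \emph{conductivity}, that is, of the response to a field.
The rigorous bounds in \cite{FSS,FM} concern the coefficient $D$.
The Einstein relation is the step that leads from one to the other.

Our starting point is an idea from Flegel's analysis of the heavy-tailed random conductance model \cite{Flegel}.
In dimensions greater than one, disorder can push the principal Dirichlet eigenvalue down only through local traps.
Borel--Cantelli arguments bound the depth of the worst trap in a box, and a path argument turns this into a lower bound for the eigenvalue.
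We apply this scheme to the operator \eqref{equ:gen}, whose traps are created by the voids of $\xi$.

Section \ref{subsec:model} fixes the notation and Section \ref{subsec:results} states the theorems.
Earlier work is discussed in Section \ref{subsec:lit}, and the proofs are outlined in Section \ref{subsec:survey}.
Section \ref{sec:BC} describes typical environments, and Section \ref{sec:path} gives the path argument.
Ballisticity is proved in Section \ref{sec:LLN} and the Einstein relation in Section \ref{sec:ER}.

\subsection{Model and main objects}\label{subsec:model}

Fix $d\ge2$, a density $\varrho>0$, a probability measure $\nu$ on $\R$, and a symmetric measurable function $U\colon\R^2\to[0,U_0]$ with $U_0<\infty$.
Let $\xi$ consist of the origin and the points of a Poisson process of intensity $\varrho$ in $\R^d$. We call its elements \emph{sites}.
The energies $(\eta_x)_{x\in\xi}$ are i.i.d.\ with law $\nu$.
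The environment $\omega=(\xi,(\eta_x)_{x\in\xi})$ has law $\Pr$, with expectation $\E$ and $L^p$-norms $\|\cdot\|_p$.
For $x\in\xi$, let $\tau_x\omega$ be the environment translated by $-x$.
The Mecke formula \cite[Chapter 4]{LP} gives, for measurable $F\ge0$ and $A\subseteq\R^d$,
\begin{align}\label{equ:MTP}
 \E\sum_{x\in\xi\cap A}F(\tau_x\omega)=\E\bigl[F(\omega)\,|\xi\cap(-A)|\bigr]\,.
\end{align}

The conductances, the jump rates and the local speed measure are
\begin{align*}
 w_{xy}=\e^{-|x-y|-U(\eta_x,\eta_y)}\one_{\{x\ne y\}}\,,\qquad r_{xy}=w_{xy}\,\e^{b(y^1-x^1)}\,,\qquad \pi_x=\sum_{y\in\xi}r_{xy}\,.
\end{align*}
We need $|b|<1$, because otherwise $\pi_x=\infty$. The chain does not explode, see Lemma \ref{lem:env}.
Its law in the environment $\omega$, started from $x$, is $P^{\omega,b}_x$, with expectation $E^{\omega,b}_x$.
The annealed law is $\bP^b=\Pr\otimes P_0^{\omega,b}$, with expectation $\bE^b$.
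The environment seen from the particle is $\omega_t=\tau_{X_t}\omega$.

The measure $m_x=\e^{2bx^1}$ is reversible. For finitely supported $f\colon\xi\to\R$ we put
\begin{align*}
 \cE(f)=\frac12\sum_{x,y\in\xi}m_xr_{xy}\bigl(f(x)-f(y)\bigr)^2\,,
\end{align*}
and we write $\cE(\cdot,\cdot)$ for the associated bilinear form.
The principal Dirichlet eigenvalue of a bounded set $B\subset\R^d$ is
\begin{align*}
 \lambda_1(B)=\inf\Bigl\{\cE(f)\colon \operatorname{supp}f\subseteq\xi\cap B,\ \sum_xm_xf(x)^2=1\Bigr\}\,.
\end{align*}
We write $B_r(x)$ for the closed Euclidean ball and $B_r=B_r(0)$.

About the unperturbed walk we use the following known result.
It is the theorem of De Masi, Ferrari, Goldstein and Wick \cite{DFGW}, applied to Mott hopping in \cite{FSS}. See also \cite{CFP} for general bounded $U$.

\begin{thm}[\cite{DFGW,FSS,CFP}]\label{thm:known}
Under $\bP^0$ the process $(\omega_t)$ is stationary, reversible and ergodic, and $X$ is an additive functional of it that is odd under time reversal.
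There is a square-integrable martingale additive functional $\mathcal M$ such that $\bE^0[(X^1_t-\mathcal M_t)^2]=o(t)$.
The limit $D=\lim_{t\to\infty}t^{-1}\bE^0[(X_t^1)^2]$ exists and lies in $(0,\infty)$.
\end{thm}

Constants $c,C\in(0,\infty)$ may change from line to line. They may always depend on $d,\varrho$ and $U_0$, and other dependences are indicated where they occur.

\subsection{Main results}\label{subsec:results}

The first theorem shows that there is no sub-ballistic phase.

\begin{thm}[Ballisticity]\label{thm:LLN}
There is a continuous function $v\colon(0,1)\to(0,\infty)$ such that for every $b\in(0,1)$
\begin{align*}
 \lim_{t\to\infty}\frac{X_t}{t}=v(b)\,\ve\qquad\bP^b\text{-a.s.}
\end{align*}
Moreover, there are $\kappa\in(0,1)$ and $c,C>0$, depending on $b$, such that for $t$ large enough
\begin{align}\label{equ:slowdown}
 \e^{-C(\log t)^d}\le\bP^b\bigl[\,|X_t-t\,v(b)\ve|>t^{1-\kappa}\bigr]\le\e^{-c(\log t)^d}\,.
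\end{align}
The lower bound already holds for the event $\{X_t=0\}$.
\end{thm}
The proof is in Section \ref{subsec:proofLLN}.
The second theorem identifies the mobility $v'(0)$, where we set $v(0)=0$.

\begin{thm}[Einstein relation]\label{thm:ER}
We have $\displaystyle\lim_{b\downarrow0}v(b)/b=D$.
\end{thm}
The proof is in Section \ref{subsec:proofER}.

In the physical model, the energies lie in $[-1,1]$ and
\begin{align}\label{equ:phys}
 \nu(\d\eta)=\tfrac{1+\alpha}2|\eta|^\alpha\,\d\eta\,,\qquad U(\eta,\eta')=\beta\bigl(|\eta|+|\eta'|+|\eta-\eta'|\bigr)\,,
\end{align}
where $\alpha\ge0$ and $\beta$ is the inverse temperature.
For this model, Faggionato, Schulz-Baldes and Spehner \cite{FSS} proved that $D$ satisfies the lower bound in \eqref{equ:Mott} below, and Faggionato and Mathieu \cite{FM} proved that it satisfies the upper bound.
Theorem \ref{thm:ER} transfers both bounds to the mobility.

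\begin{cor}[Mott's law for the mobility]
Under \eqref{equ:phys} there are $c,C>0$, depending only on $d,\varrho,\alpha$, such that for $\beta$ large enough
\begin{align}\label{equ:Mott}
 \exp\Bigl(-C\beta^{\frac{1+\alpha}{1+\alpha+d}}\Bigr)\le v'(0)\le\exp\Bigl(-c\beta^{\frac{1+\alpha}{1+\alpha+d}}\Bigr)\,.
\end{align}
\end{cor}

\begin{remark}[Dimension one]
A void of radius $r$ has probability $\e^{-cr^d}$ and delays the walk by a time at most exponential in $r$.
The delay therefore has all moments when $d\ge2$, but not when $d=1$.
On the line, with i.i.d.\ gaps $Z$ that are bounded from below, the velocity is positive if and only if $\e^{(1-b)Z}$ is integrable \cite{FGS1}.
\end{remark}

\subsection{Comparison with former results}\label{subsec:lit}

The closest results are those of Faggionato, Gantert and Salvi for $d=1$.
In \cite{FGS1} they prove a law of large numbers and give criteria for ballisticity.
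In \cite{FGS2} they derive the Einstein relation, under an exponential moment condition on the gaps, from an $L^p$-bound on the density of the steady state that is uniform in the field.
Their estimates rely on the linear order of the sites.
Proposition \ref{prop:occ} below is our substitute for this bound.

For $d\ge2$, the literature on Mott hopping concerns the walk without field.
Besides \cite{FSS,FM}, it includes the spectral gap estimates of Caputo and Faggionato \cite{CF} and the quenched invariance principle of Caputo, Faggionato and Prescott \cite{CFP}.
Faggionato \cite{Fag} identified the limiting conductivity of the associated resistor network in terms of $D$.
That problem is linear from the start, whereas in Theorem \ref{thm:ER} time tends to infinity at a fixed field.

Lebowitz and Rost \cite{LR} proved a weak form of the Einstein relation, in which time is of order $b^{-2}$. We repeat their argument in Lemma \ref{lem:LR}(ii).
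In higher dimensions, the relation for the true velocity was proved by Komorowski and Olla \cite{KO} for two-valued conductances in $d\ge3$, by Gantert, Mathieu and Piatnitski \cite{GMP} for reversible diffusions, and by Gantert, Guo and Nagel \cite{GGN} for uniformly elliptic i.i.d.\ conductances.
See \cite{MP} for the linear response of steady states and \cite{BX} for a quantitative version.
The method of \cite{GMP,GGN,MP} constructs regeneration times at scale $b^{-2}$ and uses uniform ellipticity and a finite range of dependence.
Mott hopping has neither property, and $\pi_x$ depends on the entire environment.
Our proof of Theorem \ref{thm:ER} uses no regeneration times.

Theorem \ref{thm:LLN} contrasts with the biased walk on a supercritical percolation cluster, whose velocity vanishes in strong fields \cite{BGP,Sz03,FH}.
Here long jumps allow the walk to leave dead ends.

Several tools are borrowed.
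The path argument follows \cite[Section 4]{Flegel}, which builds on \cite{BKM}.
Combining the lattice Sobolev inequality with H\"older's inequality is as in \cite{ADS}, and the truncation of the Green function is due to Stampacchia \cite{St}.
Sznitman used Dirichlet eigenvalues to control biased walks \cite{Sz03}, and the slowdown scale $(\log t)^d$ is familiar from his work \cite{Sz00}.
Approximate renewals were used for laws of large numbers by Comets and Zeitouni \cite{CZ}.

\subsection{Survey on proofs}\label{subsec:survey}

A test function supported on one site shows that $\lambda_1(B)\le\min_{x\in\xi\cap B}\pi_x$, so isolated sites lower the eigenvalue.
For a bound in the other direction, we join each site to the complement of $B$ by a path that follows the field and steps around the voids.
This shows that the eigenvalue of a large ball decays more slowly than any power of the radius (Proposition \ref{prop:gap}).
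Consequently $X^1_t\ge t^{1-o(1)}$ with very high probability.

From time to time the walk makes a jump of logarithmic length into unexplored territory, and afterwards it has almost forgotten its past.
This yields a law of large numbers with error $t^{1-\kappa}$.
Since this error is smaller than $t^{1-o(1)}$, the velocity is positive.

For Theorem \ref{thm:ER} we split space into boxes of side $L\approx1/b$.
In a typical environment, the mean displacement after time $L^2$ is close to $DL$.
We must show that the driven walk spends little time in atypical places.
A second version of the path argument bounds the time spent in a sparse subset of a box, once the box has been entered (Proposition \ref{prop:green}).
Moreover, the information that a box is entered distorts the law of the environment in it only by a bounded amount (Lemma \ref{lem:decouple}).
Together, these facts bound the time spent in atypical places in terms of the number of visited boxes.
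The same bound then controls this number as well.

\section{Borel--Cantelli arguments}\label{sec:BC}

For $i\in\Z^d$ we call $Q_i=i+[0,1)^d$ a \emph{cell}. Let $\varphi(i)$ be a site nearest to $i$, and put
\begin{align*}
 N_i=|\xi\cap Q_i|\,,\qquad R_i=|\varphi(i)-i|+d\,.
\end{align*}
The ball $B_{R_i}(i)$ contains $Q_i$, the site $\varphi(i)$, and the sites $\varphi(j)$ for all lattice neighbors $j$ of $i$.
Uniformly in $i$,
\begin{align}\label{equ:tails}
 \Pr[N_i>s]\le C\e^{-s}\,,\qquad\Pr[R_i>s]\le C\e^{-cs^d}\qquad(s\ge0)\,.
\end{align}
In particular, $R_i=o(|i|)$ a.s.\ by the Borel--Cantelli lemma.

For large integers $n$ we abbreviate $\ell=(\log n)^d$.
A sequence of events holds \emph{with overwhelming probability} (w.o.p.) if the complements have probability at most $C\e^{-c\ell}$.
Since $d\ge2$, polynomially many such events with common constants hold simultaneously w.o.p.

\begin{lem}\label{lem:env}
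Let $\eps>0$ and $|b|<1$. The event
\begin{align*}
 \cG_n=\bigl\{N_i\le(\log(n+|i|))^d\text{ for all }i\bigr\}\cap\bigl\{R_i\le\tfrac\eps6\log n\text{ for all }|i|\le n^3\bigr\}
\end{align*}
holds w.o.p. On $\cG_n$, for all $x\in\xi$ and $s\ge0$,
\begin{align}\label{equ:rates}
 \sum_{y\colon|y-x|\ge s}r_{xy}\le C\bigl(\log(n+|x|)\bigr)^d\,\e^{-(1-|b|)s/2}\,,
\end{align}
where $C$ depends on a lower bound for $1-|b|$.
Almost surely, the chain with rates $r_{xy}$ does not explode, either on $\xi$ or on any subset of $\xi$.
\end{lem}

\begin{proof}
The first claim follows from \eqref{equ:tails} and a union bound.
For \eqref{equ:rates}, we use $r_{xy}\le\e^{-(1-|b|)|x-y|}$, sum over cells, and note that $\log(n+|i|)\le\log(n+|x|)+\log(1+|i-x|)$.
Almost surely some $\cG_n$ occurs.
Then \eqref{equ:rates} shows that $V(x)=1+|x|$ satisfies $\mathcal LV\le C_nV$, also if the chain is restricted to a subset.
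Since $V$ has finite sublevel sets, this excludes explosion.
\end{proof}

Comparing the densities of finite jump sequences, we see that on the time interval $[0,t]$ the law $P_0^{\omega,b}$ has the density
\begin{align}\label{equ:Girsanov}
 Z^b_t=\exp\Bigl(bX^1_t-\int_0^t\sum_{y}w_{X_sy}\bigl(\e^{b(y^1-X_s^1)}-1\bigr)\,\d s\Bigr)
\end{align}
with respect to $P_0^{\omega,0}$, for all $|b|<1$.

\section{Path argument}\label{sec:path}

For finitely supported $f\colon\xi\to\R$ and $i\in\Z^d$, let
\begin{align*}
 f^*_i=\max_{x\in\xi\cap Q_i}|f(x)|\,,\qquad o_i=\max\bigl\{|f(x)-f(y)|\colon x,y\in\xi\cap B_{R_i}(i)\bigr\}\,,
\end{align*}
with $f_i^*=0$ if the cell is empty.
The map $\varphi$ turns a lattice path into a path in $\xi$, and a lattice step from $i$ changes $f\circ\varphi$ by at most $o_i$.
The next lemma gives the price of such a step.

\begin{lem}\label{lem:step}
Let $b\in[0,1)$. There are $\cE_i\ge0$ such that
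\begin{align*}
 o_i^2\le\e^{5R_i-2bi^1}\cE_i\quad(i\in\Z^d)\qquad\text{and}\qquad\sum_i\cE_i\le C\,\cE(f)\,,
\end{align*}
where $C$ does not depend on $b$.
\end{lem}

\begin{proof}
Put $\cE_i=\e^{U_0}\sum_{x,y}\e^{-|x-i|}m_xr_{xy}(f(x)-f(y))^2$. The second bound is clear.
For distinct sites $x,y\in B_{R_i}(i)$ we have $\e^{-|x-i|}\ge\e^{-R_i}$ and
$m_xr_{xy}=w_{xy}\e^{b(x^1+y^1)}\ge\e^{-U_0-4R_i+2bi^1}$. This gives the first bound.
\end{proof}

\subsection{The principal Dirichlet eigenvalue}

\begin{prop}\label{prop:gap}
Let $\eps,\theta>0$ and $b\in[\theta,1)$. If $n$ is large enough, depending on $\eps$ and $\theta$, then $\lambda_1(B_{n^2})\ge n^{-\eps}$ on $\cG_n$.
\end{prop}

\begin{proof}
Let $f$ be supported in $B_{n^2}$ and let $x\in\xi\cap Q_i\cap B_{n^2}$.
On $\cG_n$ the path
\begin{align*}
 x,\ \varphi(i+\ve),\ \varphi(i+2\ve),\ \dots,\ \varphi(i+3n^2\ve)
\end{align*}
ends outside $B_{n^2}$. By telescoping and Lemma \ref{lem:step},
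\begin{align*}
 \e^{bi^1}f_i^*\le\e^{bi^1}\sum_{0\le k<3n^2}o_{i+k\ve}\le n^{5\eps/12}\sum_{k\ge0}\e^{-bk}\,\cE_{i+k\ve}^{1/2}\,.
\end{align*}
Each cell that meets $B_{n^2}$ contains at most $C\ell$ sites. Young's convolution inequality therefore gives
\begin{align*}
 \sum_xm_xf(x)^2\le C\ell\sum_i\bigl(\e^{bi^1}f^*_i\bigr)^2\le C\theta^{-2}\ell\,n^{5\eps/6}\,\cE(f)\,,
\end{align*}
and the prefactor is eventually smaller than $n^\eps$.
\end{proof}

\subsection{Time spent in a box}\label{subsec:green}

For weak fields we cannot afford to pay for the worst void at every step, so we pay for each void where it occurs.
Let $0<b\le1/16$ and $L=\lceil1/b\rceil$, so that $1\le bL\le2$.
For $z\in L\Z^d$ we call $\square_z=z+[0,L)^d$ a \emph{box}. For a family $(a_i)_{i\in\Z^d}$ and $s\ge1$, put
\begin{align*}
 \av{a}_{s,z}=\Bigl(L^{-d}\sum_{i\in\square_z\cap\Z^d}|a_i|^s\Bigr)^{1/s}\,.
\end{align*}
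The voids in and downstream of $\square_z$ are measured by
\begin{align}\label{equ:Y}
 Y_z=\sum_{j\ge0}\e^{-j}\,\av{\e^{5R}}_{d,\,z+jL\ve}\,.
\end{align}

\begin{prop}\label{prop:green}
Almost surely, for all $y\in\xi$, $z\in L\Z^d$ and $\phi\colon\xi\to[0,\infty)$,
\begin{align*}
 E^{\omega,b}_y\int_0^\infty\phi(X_s)\one_{\{X_s\in\square_z\}}\,\d s\le CL^2\,Y_z\,\av{\bar\phi}_{2d,z}\,,\qquad\text{where }\ \bar\phi_i=\sum_{x\in\xi\cap Q_i}\phi(x)\,.
\end{align*}
The constant $C$ does not depend on $b$.
\end{prop}

\begin{proof}
The argument applies to each environment with finite rates and $R_i=o(|i|)$. A translation multiplies $m$ and $\cE$ by the same factor, so we may take $z=0$.
Let $p=2d/(d+1)$ and $q=2d/(d-1)$. Then $1<p<d$ and $1/p-1/q=1/d$.
We first show that all finitely supported $f$ satisfy
\begin{align}\label{equ:Sobolev}
 \av{f^*}_{q,0}^2\le CL^{2-d}\,Y_0\,\cE(f)\,.
\end{align}
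Put $\tilde f=f\circ\varphi$. The Sobolev inequality on a lattice cube gives
$\av{\tilde f}_{q,0}\le C(L\av{o}_{p,0}+\av{\tilde f}_{p,0})$.
Further, $f^*_i\le|\tilde f(i)|+o_i$ and $\av o_{q,0}\le L\av o_{p,0}$.
Since $R_i=o(|i|)$, the function $\tilde f$ has finite support, and so $|\tilde f(i)|\le\sum_{k\ge0}o_{i+k\ve}$.
Minkowski's inequality then gives $\av{\tilde f}_{p,0}\le2L\sum_{j\ge0}\av o_{p,jL\ve}$. Altogether,
\begin{align*}
 \av{f^*}_{q,0}\le CL\sum_{j\ge0}\av o_{p,jL\ve}\,.
\end{align*}
In $\square_{jL\ve}$ we have $bi^1\ge j$. Lemma \ref{lem:step} and H\"older's inequality with $\frac1p=\frac1{2d}+\frac12$ yield
\begin{align*}
 \av o_{p,jL\ve}\le C\e^{-j}\,\av{\e^{5R}}_{d,jL\ve}^{1/2}\,\bigl(L^{-d}\cE(f)\bigr)^{1/2}\,.
\end{align*}
Summing over $j$ with the Cauchy--Schwarz inequality proves \eqref{equ:Sobolev}.

Now fix a large ball containing $y$. Let $G(x)$ be the expected time spent at $x$, starting from $y$, before the ball is left. Put $u=G/m$.
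By reversibility, $\cE(u,f)=f(y)$ for all $f$ supported in the ball.
Hence $\cE(u\wedge s)\le\cE(u,u\wedge s)\le s$ for $s>0$.
We insert $f=u\wedge s$ into \eqref{equ:Sobolev} and obtain
\begin{align*}
 L^{-d}\,\bigl|\{i\in\square_0\cap\Z^d\colon u_i^*\ge s\}\bigr|\le\bigl(CL^{2-d}Y_0/s\bigr)^{d/(d-1)}\,.
\end{align*}
Since $2d/(2d-1)<d/(d-1)$, integration over $s$ gives $\av{u^*}_{2d/(2d-1),0}\le CL^{2-d}Y_0$.
As $m\le\e^4$ on $\square_0$, H\"older's inequality shows that
\begin{align*}
 \sum_{x\in\xi\cap\square_0}G(x)\phi(x)\le\e^4L^d\,\av{u^*}_{2d/(2d-1),0}\,\av{\bar\phi}_{2d,0}\le CL^2Y_0\av{\bar\phi}_{2d,0}\,.
\end{align*}
It remains to let the ball increase to $\R^d$.
\end{proof}

\section{Ballisticity}\label{sec:LLN}

In this section we fix $\theta\in(0,1/2)$ and let $b\in[\theta,1-\theta]$.
Constants may depend on $\theta$ and $\eps$, but not otherwise on $b$, and $n$ is always large.
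Probabilities refer to $\bP^b$ unless stated otherwise. Note that
\begin{align}\label{equ:rtheta}
 r_{xy}\vee r_{yx}\le\e^{-\theta|x-y|}\le\e^{-\theta(y^1-x^1)}\,.
\end{align}

\subsection{Auxiliary lemmas}

\begin{lem}\label{lem:traj}
Let $\eps\in(0,1)$. W.o.p., $\cG_n$ occurs and the following holds during $[0,3n]$.
\begin{enumerate}
\item[(i)] The walk stays in $B_{n^2}$, it makes at most $C\ell$ jumps in any time interval of length one, and each jump has length at most $\ell$.
\item[(ii)] $X^1_t-X^1_s\ge n^{-\eps}(t-s)-C\ell^2$ whenever $s\le t$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix $\omega\in\cG_n$ and let $\zeta$ be the exit time from $B_{n^2}$.
By \eqref{equ:rates}, until time $\zeta$ the total jump rate is at most $C\ell$, and the rate of jumps longer than $\ell$ is at most $C\ell\e^{-\theta\ell/2}$.
So w.o.p.\ the two bounds on jumps hold on $[0,\zeta\wedge3n]$.
They force $\zeta>3n$, because $Cn\ell^2<n^2$. This proves (i).

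The generator killed outside $B_{n^2}$ is self-adjoint with respect to $m$. Proposition \ref{prop:gap} therefore gives
\begin{align*}
 P^{\omega,b}_x[X_t=y,\ t<\zeta]\le(m_y/m_x)^{1/2}\,\e^{-\lambda_1(B_{n^2})t}\le\e^{b(y^1-x^1)-n^{-\eps}t}\,.
\end{align*}
If $y^1-x^1\le n^{-\eps}t-\ell$, then the right-hand side is at most $\e^{-b\ell}$.
The ball contains at most $C\ell n^{2d}$ sites.
The Markov property and a union bound now give (ii) for integer times, and (i) extends it to all times.
\end{proof}

The next variable measures how strongly the walk feels changes of the environment far to its left:
\begin{align*}
 J=\int_0^\infty\e^{-\theta X^1_s}\,\d s+\sum_{y\in\{X_s\colon s\ge0\}}\e^{-\theta y^1}\,.
\end{align*}

\begin{lem}\label{lem:J}
Let $\gamma=1/(2d+4)$. Then $\bE^b[1\wedge uJ]\le Cu^\gamma$ for all $u>0$.
\end{lem}

\begin{proof}
We apply Lemma \ref{lem:traj} with $\eps=1/2$ at all scales $2^kn$, $k\ge0$.
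W.o.p., $\cG_n$ occurs, the walk stays in $B_{n^2}$ until time $n$, and for every $t\ge n$ we have $X^1_t\ge t^{1/3}$ and at most $t$ jumps occur in $[t,t+1]$.
On this event the times after $n$ contribute at most $1$ to $J$.

Let $\omega\in\cG_n$ and $y\in\xi\cap B_{n^2}$. By reversibility,
$P_0^{\omega,b}[X_s=y]\le1\wedge m_y\le\e^{\theta y^1}$.
Since $\pi_y\le C\ell$, a visit to $y$ by time $n$ adds on average at least $c/\ell$ to the time spent at $y$ during $[0,n+1]$.
Such a visit therefore has probability at most $C\ell n\,\e^{\theta y^1}$.
Hence the part of $J$ that comes from times in $[0,n]$ and sites in $B_{n^2}$ has quenched mean at most $C\ell^2n^{2d+1}\le n^{2d+2}$.

By Markov's inequality, $\bP^b[J>n^{2d+3}+1]\le C/n$.
For small $u$ the claim follows with $n=\lceil u^{-\gamma}\rceil$, and for the other $u$ it is trivial.
\end{proof}

\subsection{Loss of memory}

We color the jumps of the walk. Independently of everything else, a jump from $x$ to $y$ is declared \emph{blind} with probability $\e^{U(\eta_x,\eta_y)-U_0}$.
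Blind jumps thus occur at rate $\e^{-U_0-|x-y|+b(y^1-x^1)}$, which does not involve the energies.
Let $\cF_t$ be generated by the colored trajectory on $[0,t]$.

Let $\sigma$ be an $(\cF_t)$-stopping time at which, if it is finite, the walk makes a blind jump to a site not visited before.
Let $V$ be the set of sites visited before $\sigma$, and let $\cH_\sigma$ be generated by $\cF_\sigma$ and the energies of the sites in $V$. We put
\begin{align*}
 I_\sigma=\int_0^\sigma\e^{-\theta(X^1_\sigma-X^1_s)}\,\d s+\sum_{x\in V}\e^{-\theta(X^1_\sigma-x^1)}\,.
\end{align*}

\begin{lem}\label{lem:fresh}
On $\{\sigma<\infty\}$, the conditional law of $(X_{\sigma+t}-X_\sigma)_{t\ge0}$ given $\cH_\sigma$ is within total variation distance $CI_\sigma^\gamma$ of the law of $(X_t)_{t\ge0}$ under $\bP^b$.
\end{lem}

\begin{proof}
We first determine the conditional law of the environment. Define the $\cH_\sigma$-measurable function
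\begin{align*}
 \Lambda(y,\eta)=\int_0^\sigma\e^{-|y-X_s|-U(\eta_{X_s},\eta)+b(y^1-X_s^1)}\one_{\{X_s\neq y\}}\,\d s\qquad(y\in\R^d,\ \eta\in\R)\,.
\end{align*}
Fix $k$ and consider the event that $\sigma$ is the time of the $k$th jump.
Given $\omega$, the density of the times, targets and colors of the first $k$ jumps is the product of the rates of these colored jumps, multiplied by $\prod_{y\in\xi}\e^{-\Lambda(y,\eta_y)}$.
The rates involve only visited sites.
They do not involve $\eta_{X_\sigma}$, because the last jump is blind and its target is new.

We sum over the distinct visited sites by the multivariate Mecke formula, after which the unvisited sites appear as an independent marked Poisson process.
The product form of the density then shows that, given $\cH_\sigma$,
\begin{itemize}
\item the marked sites outside $V\cup\{X_\sigma\}$ form a Poisson process with intensity measure $\e^{-\Lambda(y,\eta)}\varrho\,\d y\,\nu(\d\eta)$, and
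\item $\eta_{X_\sigma}$ is independent of them, with law proportional to $\e^{-\Lambda(X_\sigma,\eta)}\nu(\d\eta)$.
\end{itemize}

Now take an independent pair $(\omega',X')$ with law $\bP^b$, translated so that $X'$ starts at $X_\sigma$.
Independently of $X'$, reject each marked site $(y,\eta)$ of $\omega'$ with probability $1-\e^{-\Lambda(y,\eta)}$.
If $X_\sigma$ is rejected, resample its energy from the law above. Delete all other rejected sites, and add the marked sites of $V$.
The result has the conditional law of $\omega$.

The walk in this environment can be coupled to follow $X'$ until one of two things happens.
Either $X'$ visits a rejected site, or an extra clock rings, which runs at rate $\sum_{x\in V}r_{X'_sx}$.
Given $(\omega',X')$, the probability that this ever happens is at most
\begin{align*}
 \sum_{y\in\{X'_s\colon s\ge0\}}\Lambda(y,\eta'_y)+\int_0^\infty\sum_{x\in V}r_{X'_sx}\,\d s\le I_\sigma J'\,.
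\end{align*}
Here we used \eqref{equ:rtheta}, and $J'$ is the variable $J$ of the path $X'-X_\sigma$.
Lemma \ref{lem:J} finishes the proof.
\end{proof}

From now on we fix
\begin{align*}
 K=3+3/\theta\,,\qquad\eps=\frac1{8(K+2)}\,,\qquad a=3\eps\theta^{-1}\log n\,.
\end{align*}
A jump is a \emph{record} if its target has a larger first coordinate than all earlier positions.
A \emph{leap} is a blind record that exceeds the previous maximum by at least $a$.
Let $\sigma(s)$ be the time of the first leap strictly after time $s$.

\begin{lem}\label{lem:leap}
Let $s\in[0,2n]$. W.o.p., with constants independent of $s$, we have $\sigma(s)\le s+n^{1/4}$ and $I_{\sigma(s)}\le n^{-\eps}$.
\end{lem}

\begin{proof}
Let $\omega\in\cG_n$ and $x\in\xi\cap B_{n^2}$. Take a lattice point $i$ nearest to $x+(a+\eps\log n)\ve$.
The site $y=\varphi(i)$ satisfies $y^1\ge x^1+a$ and $|y-x|\le a+2\eps\log n$.
Since $\pi_x\le C\ell$, the jump that follows a record with target $x$ is a leap with quenched probability at least
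$c\ell^{-1}\e^{-a-2\eps\log n}\ge n^{-K\eps}$.

On the event of Lemma \ref{lem:traj}, the running maximum of $X^1$ grows by at least $n^{1/4-\eps}-C\ell^2$ during $(s,s+n^{1/4}]$, in steps of at most $\ell$.
So this interval contains more than $k=\lceil n^{1/4-2\eps}\rceil$ records.
Consider the event that the first $k$ records after $s$ have targets in $B_{n^2}$ and that none of them is directly followed by a leap.
By the strong Markov property, its quenched probability is at most $(1-n^{-K\eps})^k\le\exp(-n^{1/8})$. This proves the first claim.

Write $\sigma=\sigma(s)$. On the event of Lemma \ref{lem:traj}, if $\sigma\le3n$ and $t<\sigma$, then
\begin{align*}
 X^1_\sigma-X^1_t\ge a\vee\bigl(n^{-\eps}(\sigma-t)-C\ell^2\bigr)\,.
\end{align*}
At most $C\ell$ sites are visited per unit of time.
Thus $I_\sigma\le Cn^\eps\ell^3\e^{-\theta a}=C\ell^3n^{-2\eps}\le n^{-\eps}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:LLN}}\label{subsec:proofLLN}

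\emph{Existence of the velocity.}
Let $\psi$ be the nearest-point projection of $\R^d$ onto $B_{\sqrt n\ell^3}$.
By reflection symmetry, $\bE^b\psi(X_{\sqrt n})=\sqrt n\,v_n\ve$ for some $v_n\in\R$.
Put $s_j=j\sqrt n$. For integers $0\le j\le2\sqrt n$, let $\sigma_j=\sigma(s_j)$ and let $\mathcal A_j\in\cH_{\sigma_j}$ be the event of Lemma \ref{lem:leap} with $s=s_j$. Define
\begin{align*}
 \Delta_j=\psi(X_{s_{j+1}}-X_{s_j})\,,\qquad\Delta_j'=\psi(X_{\sigma_j+\sqrt n}-X_{\sigma_j})\,\one_{\mathcal A_j}\,.
\end{align*}
By Lemmas \ref{lem:traj}(i) and \ref{lem:leap}, w.o.p.\ $\mathcal A_j$ occurs, $\Delta_j=X_{s_{j+1}}-X_{s_j}$, and $|\Delta_j-\Delta'_j|\le Cn^{1/4}\ell^2$.
Since $\cF_{s_j}\subseteq\cH_{\sigma_j}$, Lemma \ref{lem:fresh} gives
\begin{align*}
 \Bigl|\bE^b[\Delta_j'\mid\cF_{s_j}]-\sqrt n\,v_n\ve\,\bP^b[\mathcal A_j\mid\cF_{s_j}]\Bigr|\le C\sqrt n\,\ell^3n^{-\gamma\eps}\,.
\end{align*}
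If an event holds w.o.p., then by Markov's inequality its conditional probability given $\cF_{s_j}$ exceeds $1-1/n$ w.o.p.
With $\kappa=\gamma\eps/3<1/10$, we conclude that w.o.p.
\begin{align*}
 \bigl|\bE^b[\Delta_j\mid\cF_{s_j}]-\sqrt n\,v_n\ve\bigr|\le n^{1/2-2\kappa}\qquad\text{for all }j\le2\sqrt n\,.
\end{align*}
The martingale differences $\Delta_j-\bE^b[\Delta_j\mid\cF_{s_j}]$ are bounded by $2\sqrt n\ell^3$.
By Azuma's inequality, w.o.p.\ all their partial sums have norm at most $n^{4/5}$.
Using Lemma \ref{lem:traj}(i) between the times $s_j$, we obtain
\begin{align}\label{equ:vn}
 \sup_{t\le2n}|X_t-t\,v_n\ve|\le Cn^{1-2\kappa}\qquad\text{w.o.p.}
\end{align}
For $n\le n'\le2n$, the events in \eqref{equ:vn} for $n$ and for $n'$ intersect. Taking $t=n$ gives $|v_n-v_{n'}|\le Cn^{-2\kappa}$.
Hence $v_n$ converges to some $v(b)$ with $|v_n-v(b)|\le Cn^{-2\kappa}$, and
\begin{align}\label{equ:v}
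 \sup_{t\le2n}|X_t-t\,v(b)\ve|\le Cn^{1-2\kappa}\qquad\text{w.o.p.}
\end{align}
This implies the upper bound in \eqref{equ:slowdown}. The Borel--Cantelli lemma gives the almost sure convergence.

\medskip\noindent\emph{Positivity.}
We combine \eqref{equ:v} with Lemma \ref{lem:traj}(ii), now applied with $\kappa$ in place of $\eps$. With positive probability,
\begin{align*}
 n^{1-\kappa}-C\ell^2\le X_n^1\le n\,v(b)+Cn^{1-2\kappa}\,.
\end{align*}
For large $n$ this forces $v(b)>0$.

\medskip\noindent\emph{Continuity.}
The density \eqref{equ:Girsanov} is continuous in $b$.
By Scheff\'e's lemma, the law of $X_n$ under $\bP^b$ is continuous in $b$ in total variation.
The constants in \eqref{equ:v} are uniform on $[\theta,1-\theta]$.
Therefore, if $n$ is large and $b'$ is close enough to $b$, the two balls of radius $Cn^{1-2\kappa}$ around $nv(b)\ve$ and $nv(b')\ve$ both contain $X_n$ with $\bP^b$-probability greater than $1/2$.
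So $\limsup_{b'\to b}|v(b')-v(b)|\le2Cn^{-2\kappa}$. Since $n$ and $\theta$ are arbitrary, $v$ is continuous on $(0,1)$.

\medskip\noindent\emph{The lower bound in \eqref{equ:slowdown}.}
With probability at least $\e^{-C(\log t)^d}$, the origin is the only site in the ball of radius $2\theta^{-1}\log t$.
Given this event, $\pi_0$ has mean at most $1/t$ for large $t$.
By Jensen's inequality, the walk then stays at the origin until time $t$ with conditional probability at least $\e^{-1}$.
Since $v(b)>0$, this proves the claim.\qed

\section{The Einstein relation}\label{sec:ER}

Throughout this section $0<b\le1/16$, $L=\lceil1/b\rceil$ and $T=L^2$. \emph{No constant depends on $b$.}

A function of the environment has \emph{range} $r$ if it depends only on the marked sites in $B_r$.
We measure locality at scale $L$ by
\begin{align*}
 \delta_0(F)=\|F\|_{8d}\,,\qquad\delta_k(F)=\inf\bigl\{\|F-F'\|_{8d}\colon F'\text{ has range }kL\bigr\}\quad(k\ge1)\,,
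\end{align*}
and we put $\|F\|_*=\sum_{k\ge0}(k+1)^d\,\delta_k(F)$. Note that $\delta_k(F)\le\|F\|_{8d}$.

\subsection{The diffusive time scale}

Let $M_t=X^1_t-\int_0^t\mathfrak d(\omega_s)\,\d s$, where $\mathfrak d=\sum_yw_{0y}\,y^1$.
Under $\bP^0$ this is a martingale with $\bE^0M_t^2=\Gamma t$, where $\Gamma=\E\sum_yw_{0y}(y^1)^2$.
For $|a|\le1/2$, formula \eqref{equ:Girsanov} reads
\begin{align}\label{equ:ZM}
 Z^a_t=\e^{aM_t-\Theta^a_t}\,,\qquad\Theta_t^a=\int_0^t\vartheta_a(\omega_s)\,\d s\,,\qquad\vartheta_a=\sum_yw_{0y}\bigl(\e^{ay^1}-1-ay^1\bigr)\,.
\end{align}

\begin{lem}\label{lem:moments}
Let $t\ge16$ and $k\ge1$. Then $\bE^0[(Z^b_t)^4]$, as well as the $k$th moments of $t^{-1/2}\sup_{s\le t}|X_s|$ under $\bP^0$ and $\bP^b$, are bounded in terms of $k$ and an upper bound for $b^2t$.
\end{lem}

\begin{proof}
We have $0\le\vartheta_a\le a^2S$ with $S=\sum_{y\in\xi}|y|^2\e^{-|y|/2}$.
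The summand is a bounded integrable function of $y$, so $S$ has all exponential moments.
Jensen's inequality and stationarity give $\bE^0\e^{\Theta_t^a}\le\E\e^{a^2tS}$.
For $|a|\le1/4$ we write $\e^{aM_t}=(Z_t^{2a})^{1/2}\e^{\Theta_t^{2a}/2}$. Since $\bE^0Z_t^{2a}=1$, the Cauchy--Schwarz inequality yields
\begin{align*}
 \bE^0\e^{aM_t}\le\bigl(\E\e^{4a^2tS}\bigr)^{1/2}\,.
\end{align*}
The choice $a=4b$ bounds $\bE^0[(Z_t^b)^4]$.
The choices $a=\pm t^{-1/2}$ and Doob's inequality bound all moments of $t^{-1/2}\sup_{s\le t}|M_s|$ under $\bP^0$.

Let $\hat M$ be the martingale $M$ of the trajectory reversed at time $t$. By Theorem \ref{thm:known} it has the same law as $M$.
Outside the jump times we have the forward--backward decomposition \cite{LZ}
\begin{align*}
 2X^1_s=M_s-(\hat M_t-\hat M_{t-s})\,.
\end{align*}
Under $\bP^0$ all coordinates of $X$ have the same law, so the claim for $\bP^0$ follows.
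The Cauchy--Schwarz inequality and the bound on $Z_t^b$ transfer it to $\bP^b$.
\end{proof}

Let $X^*_s=L^{-1}\sup_{u\le T}|X_{s+u}-X_s|$ and
\begin{align*}
 f_b(\omega)=L^{-1}E_0^{\omega,b}\bigl[X_T^1\bigr]\,,\qquad g_b(\omega)=E_0^{\omega,b}\bigl[(1+X_0^*)^d\bigr]\,.
\end{align*}

\begin{lem}\label{lem:LR}
\begin{enumerate}
\item[(i)] The functions $f_b$ and $g_b$ are bounded in every $L^p(\Pr)$, $p<\infty$, uniformly in $b$. Moreover, $\delta_k(f_b)+\delta_k(g_b)\le Ck^{-d-2}$ for $k\ge1$.
\item[(ii)] $\|f_b-D\|_*\to0$ as $b\downarrow0$.
\item[(iii)] $\sup_b\|(g_b-K)_+\|_*\to0$ as $K\to\infty$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Since $b^2T\le4$, the first claim follows from Lemma \ref{lem:moments} and Jensen's inequality.
Define $f_{b,k}$ and $g_{b,k}$ in the same way for the walk on $\xi\cap B_{kL}$. These functions have range $kL$.
The two walks can be coupled to agree until $X$ leaves $B_{kL}$. Hence
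\begin{align*}
 |f_b-f_{b,k}|+|g_b-g_{b,k}|\le4E_0^{\omega,b}\bigl[(1+X^*_0)^d\,\one_{\{X_0^*>k\}}\bigr]\,.
\end{align*}
By Lemma \ref{lem:moments}, the $L^{8d}$-norm of the right-hand side is at most $Ck^{-d-2}$.

(ii) Let $\mathcal M$ be as in Theorem \ref{thm:known}.
The increments of the martingale $(\mathcal M,M)$ over unit time intervals are stationary, ergodic and square-integrable under $\bP^0$.
By Birkhoff's theorem, the conditional variance condition and the conditional Lindeberg condition hold almost surely.
So for $\Pr$-a.e.\ $\omega$ the martingale central limit theorem applies under $P_0^{\omega,0}$, and $L^{-1}(\mathcal M_T,M_T)$ converges in law to a centered Gaussian vector $(G_1,G_2)$.
We have $\operatorname{Var}G_2=\Gamma$ and
\begin{align*}
 \operatorname{Cov}(G_1,G_2)=\lim_{t\to\infty}t^{-1}\bE^0[X^1_tM_t]=\lim_{t\to\infty}t^{-1}\bE^0[(X^1_t)^2]=D\,.
\end{align*}
The second equality holds because $X^1_t$ is odd and $\int_0^t\mathfrak d(\omega_s)\,\d s$ is even under time reversal.

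As $b\downarrow0$ we have $bL\to1$. Taylor's formula and the ergodic theorem give $\Theta^b_T\to\Gamma/2$ in probability.
Also $L^{-1}(X_T^1-\mathcal M_T)\to0$ in probability.
By \eqref{equ:ZM}, the quenched law of $L^{-1}X^1_TZ^b_T$ therefore converges, in $\Pr$-probability, to the law of $G_1\e^{G_2-\Gamma/2}$.
The latter variable has mean $\operatorname{Cov}(G_1,G_2)=D$.
By Lemma \ref{lem:moments}, $L^{-1}X^1_TZ^b_T$ is bounded in $L^2(\bP^0)$. A truncation thus gives
\begin{align*}
 f_b=E_0^{\omega,0}\bigl[L^{-1}X^1_TZ^b_T\bigr]\to D\qquad\text{in $\Pr$-probability.}
\end{align*}
By (i), the convergence also holds in $L^{8d}$.
For $k\ge1$ we have $\delta_k(f_b-D)\le\|f_b-D\|_{8d}\wedge Ck^{-d-2}$, and (ii) follows by dominated convergence.

(iii) By (i), $\|(g_b-K)_+\|_{8d}\le\|g_b^2\|_{8d}/K\le C/K$.
The map $u\mapsto(u-K)_+$ is $1$-Lipschitz, so $\delta_k((g_b-K)_+)\le C(K^{-1}\wedge k^{-d-2})$ for $k\ge1$.
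Dominated convergence applies again.
\end{proof}

\subsection{A uniform occupation estimate}

Fix $t>0$. For $A\subset\R^d$ let $h(A)$ be the quenched probability $P_0^{\omega,b}$ of visiting $A$ during $[0,t]$. Then
\begin{align*}
 \cN(t)=\sum_{z\in L\Z^d}\E\,h(\square_z)
\end{align*}
is the expected number of boxes visited up to time $t$. It is finite by Lemma \ref{lem:moments}.

The sites in $A$ attract the walk from any distance, so $h(A)$ depends on the environment in $A$.
The next lemma shows that this dependence is weak, whatever the size of $A$.

\begin{lem}\label{lem:decouple}
Let $A$ be a finite union of cells, and let $W\ge0$ depend only on the marked sites in $A$. Then
\begin{align*}
 \E[h(A)\,W]\le C\,\|W\|_2\,\E\,h(A)\,,
\end{align*}
where $C$ depends neither on $A$ nor on $t$.
\end{lem}

\begin{proof}
If $0\in A$, then $h(A)=1$ and the claim is trivial.
Otherwise let $X'$ be the walk on $\xi\setminus A$ started at $0$.
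Until it enters $A$, the walk $X$ has the law of $X'$ killed at rate $\sum_{y\in\xi\cap A}r_{X'_sy}$.
So $h(A)$ is the quenched mean of $1-\e^{-H}$, where
\begin{align*}
 H=\int_0^t\sum_{y\in\xi\cap A}r_{X_s'y}\,\d s\,.
\end{align*}
Condition on $X'$ and on the environment outside $A$. This does not change the law of the environment in $A$.
For the cells $Q_i\subseteq A$ put
\begin{align*}
 H_i=\int_0^t\e^{-|i-X'_s|+b(i-X'_s)\cdot\ve}\,\d s\,,\qquad\bar H=\sum_iH_i\,.
\end{align*}
These numbers are now fixed, and $c\sum_iN_iH_i\le H\le C\sum_iN_iH_i$.
The $N_i$ are Poisson variables with mean $\varrho$.
Hence $H$ has conditional mean at least $c\bar H$ and conditional $L^2$-norm at most $C\bar H$.

By the Paley--Zygmund inequality, $H\ge c\bar H$ with conditional probability at least $c$.
So the conditional mean of $1-\e^{-H}$ is at least $c(1\wedge\bar H)$, while its conditional $L^2$-norm is at most $C(1\wedge\bar H)$.
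The Cauchy--Schwarz inequality now bounds the conditional mean of $(1-\e^{-H})W$ by $C\|W\|_2$ times that of $1-\e^{-H}$.
It remains to take expectations.
\end{proof}

\begin{prop}\label{prop:occ}
For all $t>0$ and all measurable $F$ with $\|F\|_*<\infty$,
\begin{align*}
 \int_0^t\bE^b|F(\omega_s)|\,\d s\le C\,T\,\cN(t)\,\|F\|_*\,.
\end{align*}
\end{prop}

\begin{proof}
First let $F\ge0$ have range $kL$ with $k\ge1$. We claim that
\begin{align}\label{equ:occlocal}
 \int_0^t\bE^bF(\omega_s)\,\d s\le Ck^d\,T\,\cN(t)\,\|F\|_{8d}\,.
\end{align}
Put $\phi(x)=F(\tau_x\omega)$ and $\Phi_z=\av{\bar\phi}_{2d,z}$.
We apply the strong Markov property at the first visit to each box, followed by Proposition \ref{prop:green}. This gives
\begin{align}\label{equ:occ1}
 \int_0^t\bE^bF(\omega_s)\,\d s\le CT\sum_{z\in L\Z^d}\E\bigl[h(\square_z)\,Y_z\Phi_z\bigr]\,.
\end{align}
By \eqref{equ:MTP} and the Cauchy--Schwarz inequality, $\E\sum_{x\in\xi\cap Q_i}\phi(x)^{4d}\le C\|F\|_{8d}^{4d}$.
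Since $\bar\phi_i\le N_i\,(\sum_{x\in\xi\cap Q_i}\phi(x)^{4d})^{1/(4d)}$, H\"older's inequality gives $\|\bar\phi_i\|_{2d}\le C\|F\|_{8d}$. Therefore
\begin{align*}
 \|\Phi_z\|_4\le\|\Phi_z\|_{2d}\le C\|F\|_{8d}\,.
\end{align*}

Define $Y_z^{(n)}$ by keeping only the terms $j<n$ in \eqref{equ:Y} and replacing $R_i$ by $R_i\wedge n$.
Then $Y_z^{(0)}=0$ and $Y_z^{(n)}\uparrow Y_z$.
Since $d\ge2$, \eqref{equ:tails} implies $\|\e^{5R_i}\one_{\{R_i>n\}}\|_{4d}\le C\e^{-n}$ for all $n\ge0$.
By Minkowski's inequality, $\|Y_z-Y_z^{(n)}\|_4\le C\e^{-n}$.
Thus $Y_z\Phi_z=\sum_{n\ge0}W_{z,n}$ with
\begin{align*}
 W_{z,n}=\bigl(Y_z^{(n+1)}-Y_z^{(n)}\bigr)\Phi_z\ge0\,,\qquad\|W_{z,n}\|_2\le C\e^{-n}\|F\|_{8d}\,.
\end{align*}
The variable $W_{z,n}$ depends only on the environment in $z+A_n$, where $A_n\supseteq\square_0$ is a deterministic union of at most $C(k+n)^d$ boxes.
We bound $h(\square_z)$ by $h(z+A_n)$, apply Lemma \ref{lem:decouple}, and use the subadditivity of $h$:
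\begin{align*}
 \sum_z\E\bigl[h(\square_z)W_{z,n}\bigr]\le C\e^{-n}\|F\|_{8d}\sum_z\E\,h(z+A_n)\le C\e^{-n}(k+n)^d\,\|F\|_{8d}\,\cN(t)\,.
\end{align*}
Summing over $n$ and inserting the result into \eqref{equ:occ1} proves \eqref{equ:occlocal}.

For general $F$, let $F_0=0$, and for $k\ge1$ let $F_k$ be the conditional expectation of $F$ given the environment in $B_{kL}$.
Then $\|F-F_k\|_{8d}\le2\delta_k(F)$, and so $\|F_{k+1}-F_k\|_{8d}\le4\delta_k(F)$.
By martingale convergence, $|F|\le\sum_{k\ge0}|F_{k+1}-F_k|$ almost surely.
By \eqref{equ:MTP}, this almost surely holds at all $\tau_x\omega$, $x\in\xi$, simultaneously.
We conclude by applying \eqref{equ:occlocal} to each summand.
\end{proof}

\subsection{Proof of Theorem \ref{thm:ER}}\label{subsec:proofER}

Let $t\ge T$. We first bound $\cN(t)$.
For every $u\in[0,T)$, the interval $[0,t]$ is covered by $[0,T]$ and the intervals $[s,s+T]$ with $s\in\{u,u+T,u+2T,\dots\}$ and $s\le t$.
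During $[s,s+T]$ the walk visits at most $C(1+X^*_s)^d$ boxes. We average over $u$ and use the Markov property to obtain
\begin{align}\label{equ:NXi}
 \cN(t)\le C\,\Xi(t)\,,\qquad\text{where}\quad\Xi(t)=\E g_b+\frac1T\int_0^t\bE^bg_b(\omega_s)\,\d s\,.
\end{align}
On the other hand, $g_b\le K+(g_b-K)_+$, so Proposition \ref{prop:occ} gives
\begin{align}\label{equ:XiN}
 \Xi(t)\le C+Kt/T+C\,\|(g_b-K)_+\|_*\,\cN(t)\,.
\end{align}
Insert \eqref{equ:XiN} into \eqref{equ:NXi}.
By Lemma \ref{lem:LR}(iii) we can choose $K$, independently of $b$, such that the coefficient of $\cN(t)$ on the right is at most $1/2$.
Since $\cN(t)<\infty$, it follows that
\begin{align}\label{equ:N}
 \cN(t)+\Xi(t)\le Ct/T\,.
\end{align}

The same covering shows that $|X_t|\le L\bigl(X_0^*+T^{-1}\int_0^tX_s^*\,\d s\bigr)$.
Since $(X^*_s)^2\le(1+X_s^*)^d$, the Cauchy--Schwarz inequality and \eqref{equ:N} give
\begin{align*}
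 \bE^b|X_t|^2\le2L^2\,\frac tT\,\Xi(t)\le C\,\frac{t^2}{L^2}\,.
\end{align*}
So $X_t/t$ is uniformly integrable, and Theorem \ref{thm:LLN} implies $t^{-1}\bE^bX^1_t\to v(b)$.

By the Markov property, $\bE^b[X^1_{s+T}-X^1_s]=L\,\bE^bf_b(\omega_s)$. Hence, as $t\to\infty$,
\begin{align*}
 \frac1t\int_0^t\bE^bf_b(\omega_s)\,\d s=\frac1{Lt}\Bigl(\int_t^{t+T}\bE^bX^1_s\,\d s-\int_0^T\bE^bX^1_s\,\d s\Bigr)\longrightarrow\frac TL\,v(b)=L\,v(b)\,.
\end{align*}
Finally, we apply Proposition \ref{prop:occ} to $f_b-D$ and use \eqref{equ:N}:
\begin{align*}
 |L\,v(b)-D|\le\limsup_{t\to\infty}\frac1t\int_0^t\bE^b|f_b(\omega_s)-D|\,\d s\le C\,\|f_b-D\|_*\,.
\end{align*}
By Lemma \ref{lem:LR}(ii), the right-hand side tends to zero as $b\downarrow0$. Since $bL\to1$, we conclude that $v(b)/b\to D$.\qed

\begin{thebibliography}{DFGW89}
\small

\bibitem[ADS16]{ADS} S.~Andres, J.-D.~Deuschel, and M.~Slowik. Harnack inequalities on weighted graphs and some applications to the random conductance model. \emph{Probab. Theory Related Fields} 164, 2016.

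\bibitem[BGP03]{BGP} N.~Berger, N.~Gantert, and Y.~Peres. The speed of biased random walk on percolation clusters. \emph{Probab. Theory Related Fields} 126, 2003.

\bibitem[BKM15]{BKM} O.~Boukhadra, T.~Kumagai, and P.~Mathieu. Harnack inequalities and local central limit theorem for the polynomial lower tail random conductance model. \emph{J. Math. Soc. Japan} 67, 2015.

\bibitem[BX26]{BX} A.~Bou-Rabee and R.~Xu. Quantitative Einstein relation for reversible diffusions in a random environment. arXiv:2605.26082, 2026.

\bibitem[CF07]{CF} P.~Caputo and A.~Faggionato. Isoperimetric inequalities and mixing time for a random walk on a random point process. \emph{Ann. Appl. Probab.} 17, 2007.

\bibitem[CFP13]{CFP} P.~Caputo, A.~Faggionato, and T.~Prescott. Invariance principle for Mott variable range hopping and other walks on point processes. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 49, 2013.

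\bibitem[CZ04]{CZ} F.~Comets and O.~Zeitouni. A law of large numbers for random walks in random mixing environments. \emph{Ann. Probab.} 32, 2004.

\bibitem[DFGW89]{DFGW} A.~De Masi, P.~A.~Ferrari, S.~Goldstein, and W.~D.~Wick. An invariance principle for reversible Markov processes. Applications to random motions in random environments. \emph{J. Stat. Phys.} 55, 1989.

\bibitem[Fag21]{Fag} A.~Faggionato. Scaling limit of the directional conductivity of random resistor networks on simple point processes. arXiv preprint, 2021.

\bibitem[FGS18]{FGS1} A.~Faggionato, N.~Gantert, and M.~Salvi. The velocity of 1d Mott variable-range hopping with external field. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 54, 2018.

\bibitem[FGS19]{FGS2} A.~Faggionato, N.~Gantert, and M.~Salvi. Einstein relation and linear response in one-dimensional Mott variable-range hopping. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 55, 2019. arXiv:1708.09610.

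\bibitem[FH14]{FH} A.~Fribergh and A.~Hammond. Phase transition for the speed of the biased random walk on the supercritical percolation cluster. \emph{Comm. Pure Appl. Math.} 67, 2014.

\bibitem[Fle18]{Flegel} F.~Flegel. Localization of the principal Dirichlet eigenvector in the heavy-tailed random conductance model. \emph{Electron. J. Probab.} 23, 2018. arXiv:1608.02415.

\bibitem[FM08]{FM} A.~Faggionato and P.~Mathieu. Mott law as upper bound for a random walk in a random environment. \emph{Comm. Math. Phys.} 281, 2008.

\bibitem[FSS06]{FSS} A.~Faggionato, H.~Schulz-Baldes, and D.~Spehner. Mott law as lower bound for a random walk in a random environment. \emph{Comm. Math. Phys.} 263, 2006.

\bibitem[GGN17]{GGN} N.~Gantert, X.~Guo, and J.~Nagel. Einstein relation and steady states for the random conductance model. \emph{Ann. Probab.} 45, 2017. arXiv:1512.01884.

\bibitem[GMP12]{GMP} N.~Gantert, P.~Mathieu, and A.~Piatnitski. Einstein relation for reversible diffusions in a random environment. \emph{Comm. Pure Appl. Math.} 65, 2012.

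\bibitem[KO05]{KO} T.~Komorowski and S.~Olla. Einstein relation for random walks in random environments. \emph{Stochastic Process. Appl.} 115, 2005.

\bibitem[LP17]{LP} G.~Last and M.~Penrose. \emph{Lectures on the Poisson Process}. Cambridge University Press, 2017.

\bibitem[LR94]{LR} J.~L.~Lebowitz and H.~Rost. The Einstein relation for the displacement of a test particle in a random environment. \emph{Stochastic Process. Appl.} 54, 1994.

\bibitem[LZ88]{LZ} T.~J.~Lyons and W.~A.~Zheng. A crossing estimate for the canonical process on a Dirichlet space and a tightness result. \emph{Ast\'erisque} 157--158, 1988.

\bibitem[MP18]{MP} P.~Mathieu and A.~Piatnitski. Steady states, fluctuation--dissipation theorems and homogenization for reversible diffusions in a random environment. \emph{Arch. Ration. Mech. Anal.} 230, 2018.

\bibitem[Sta65]{St} G.~Stampacchia. Le probl\`eme de Dirichlet pour les \'equations elliptiques du second ordre \`a coefficients discontinus. \emph{Ann. Inst. Fourier} 15, 1965.

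\bibitem[Szn00]{Sz00} A.-S.~Sznitman. Slowdown estimates and central limit theorem for random walks in random environment. \emph{J. Eur. Math. Soc.} 2, 2000.

\bibitem[Szn03]{Sz03} A.-S.~Sznitman. On the anisotropic walk on the supercritical percolation cluster. \emph{Comm. Math. Phys.} 240, 2003.

\end{thebibliography}
\end{document}
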